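\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\pa}[1]{\left(#1\right)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{\textbf{Remark}}
\numberwithin{equation}{section}

\title{Sharp isolation results for Bach-flat four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the optimal lower bound of Gursky and LeBrun for the self-dual Weyl energy of Einstein four-manifolds holds for all Bach-flat metrics with non-negative Yamabe invariant, and we characterize the equality case. As a consequence, we obtain a conformal gap theorem with the best constant, together with explicit isolation results on $\mathbb S^4$ and $\mathbb{CP}^2$.
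\end{abstract}

\maketitle

\section{Introduction and main results}

A classical way of selecting \emph{canonical} metrics on a manifold is to look for critical points of a curvature functional. On a compact oriented four-manifold $M$, the basic conformally invariant example is the \emph{Weyl functional}
\[
\mathfrak W(g)=\int_M\pa{|W^+|^2+|W^-|^2}dV_g.
\]
Here $W^\pm$, the self-dual and anti-self-dual parts of the Weyl tensor, are normed as endomorphisms of $\Lambda^\pm$. The critical points of $\mathfrak W$ are called \emph{Bach-flat}. They include all conformally Einstein metrics and all metrics with $W^+\equiv0$ or $W^-\equiv0$, and there are further compact examples (see e.g.\ \cite{LeBrun}).

Several sharp estimates for $W^+$ are known when the Yamabe invariant $Y(M,[g])$ is positive. Gursky (\cite{Gursky98}) showed that, if $b^+(M)>0$, then
\begin{equation}\label{main ineq}
\int_M|W^+|^2dV_g\geq\frac{4\pi^2}{3}\pa{2\chi(M)+3\tau(M)},
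\end{equation}
where $\chi$ is the Euler characteristic and $\tau$ is the signature. When $b^+(M)=0$ this may fail, as small perturbations of the round sphere show. The topological assumption can, however, be traded for an equation. Gursky and LeBrun (\cite{GL}) proved \eqref{main ineq} for Einstein metrics with $W^+\not\equiv0$, and Gursky (\cite{Gursky00}) proved it whenever $W^+$ is non-zero and divergence-free. These isolation theorems rely on the Bochner--Weitzenb\"ock formula and the refined Kato inequality that come with the first order equation $\diver W^+=0$.

The Bach equation is only of second order in $W^+$, and the known isolation results are much weaker. Chang, Qing and Yang (\cite{CQY}) proved that a Bach-flat metric with positive Yamabe invariant, bounded Weyl energy and total $\sigma_2$-curvature close enough to that of $\mathbb S^4$ is conformally round. The energy bound was later removed by Li, Qing and Shi (\cite{LQS}), and analogous results near $\mathbb{CP}^2$ and $\mathbb S^2\times\mathbb S^2$ are due to Zhang (\cite{Zhang}). These theorems do not determine the size of the gap. In the proof of their sphere theorem, Chang, Gursky and Yang (\cite{CGY03}) dealt with Bach-flat metrics at the explicit level $\mathfrak W=4\pi^2\chi(M)$, through identities that involve $W^+$ and $W^-$ together.

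This leaves the question of whether the optimal inequality \eqref{main ineq} holds for Bach-flat metrics. Our main result answers it.

\begin{theorem}\label{thm main}
Let $(M,g)$ be a compact oriented Bach-flat four-manifold with $Y(M,[g])\geq0$. Then either $W^+\equiv0$ or
\[
\int_M|W^+|^2dV_g\geq\frac{4\pi^2}{3}\pa{2\chi(M)+3\tau(M)}.
\]
If $W^+\not\equiv0$, equality holds if and only if $g$ is conformal to an Einstein metric of positive scalar curvature which is K\"ahler, compatibly with the orientation, on $M$ or on a double cover.
\end{theorem}

Nothing is assumed here about $W^-$. Applying the theorem to both orientations, we obtain a conformal gap theorem with the best constant.

\begin{theorem}\label{thm class}
Let $(M,g)$ be a compact oriented Bach-flat four-manifold with $Y(M,[g])\geq0$ and $\chi(M)>0$. If
\begin{equation}\label{pinch}
\mathfrak W(g)\leq\frac{16\pi^2}{3}\chi(M),
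\end{equation}
then, up to orientation, $(M,g)$ is conformal to the round $\mathbb S^4$, to $\mathbb{CP}^2$ with the Fubini--Study metric, or to a Riemannian quotient of the product $\mathbb S^2\times\mathbb S^2$ of two unit spheres. Equality holds in \eqref{pinch} exactly in the last case.
\end{theorem}

\begin{cor}\label{cor gap}
Let $g$ be a Bach-flat metric on $M$ with $Y(M,[g])\geq0$.
\begin{itemize}
\item[(i)] If $M$ is a homotopy $4$-sphere and $\mathfrak W(g)\leq\frac{32}{3}\pi^2$, then $(M,g)$ is conformal to the round sphere.
\item[(ii)] If $M$ is homeomorphic to $\mathbb{CP}^2$ and $\mathfrak W(g)\leq20\pi^2$, then $(M,g)$ is conformal to $\mathbb{CP}^2$ with the Fubini--Study metric, for which $\mathfrak W=12\pi^2$.
\end{itemize}
\end{cor}

\begin{rem}
Theorem \ref{thm main} is optimal even among manifolds with $b^+=0$. Indeed, the quotient of $\mathbb S^2\times\mathbb S^2$ by the product of the antipodal maps is an oriented rational homology sphere which realizes equality, with $\mathfrak W=\frac{32}{3}\pi^2$. We do not claim that the constants in Corollary \ref{cor gap} are optimal on $\mathbb S^4$ and $\mathbb{CP}^2$ themselves.
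\end{rem}

The proof of Theorem \ref{thm main} has two parts. Let $S$ be the scalar curvature and $\mathring{\ric}$ the trace-free Ricci tensor, and set
\begin{equation}\label{def f}
\sigma=\frac{S^2}{24}-\frac12|\mathring{\ric}|^2,\qquad m=2\sqrt6\,|W^+|,\qquad f=S-m.
\end{equation}
The function $f$ is the modified scalar curvature of \cite{Gursky00,GL}. We first construct a good representative of the conformal class. The Bach equation plays no role in this step.

\begin{theorem}\label{thm gauge}
Let $(M,g_0)$ be a compact oriented four-manifold such that
\[
Y(M,[g_0])>2\sqrt6\,\|W^+\|_{L^2}\qquad\text{and}\qquad\int_M\sigma\,dV_{g_0}\geq\int_M|W^+|^2dV_{g_0}.
\]
Then, for every $\delta>0$, there is a metric $g=e^{2u}g_0$, $u\in C^2(M)$, whose modified scalar curvature is of class $C^2$ and satisfies
\begin{equation}\label{gauge}
f>0,\qquad\delta\Delta f\leq\sigma-|W^+|^2.
\end{equation}
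\end{theorem}

We then prove a vanishing theorem for such a representative.

\begin{theorem}\label{thm vanishing}
Let $(M,g_0)$ be a compact oriented Bach-flat four-manifold. If a metric $g=e^{2u}g_0$, with $u,f\in C^2(M)$, satisfies \eqref{gauge} with $\delta=\frac19$, then $W^+\equiv0$.
\end{theorem}

\begin{rem}
With $S$ in place of $f$, equations of the type \eqref{gauge} were introduced by Chang, Gursky and Yang (\cite{CGY02}), building on \cite{CY,Gursky98}. The idea of combining such a conformal metric with a Weitzenb\"ock formula for the divergence of a Weyl-type tensor is due to Gover and Gursky (\cite{GG}), who used it for the linear deformation theory of anti-self-dual metrics. In our situation the estimates must also remain sharp near K\"ahler--Einstein metrics. For this we test the Bach equation against $|W^+|\mathring{\ric}$, and we absorb the resulting cubic term by a Hardy inequality derived from \eqref{gauge}.
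\end{rem}

Section \ref{sec prelim} collects the notation and the local formulas. Theorem \ref{thm gauge} is proved in Section \ref{sec gauge} and Theorem \ref{thm vanishing} in Section \ref{sec vanishing}. In Section \ref{sec isolation} we deduce the isolation results.

\section{Preliminaries}\label{sec prelim}

All manifolds are connected, compact, oriented and without boundary. We compute in local orthonormal frames and sum over repeated indices. Our conventions are that $R_{1212}$ is a sectional curvature and $\Delta=\operatorname{tr}\nabla^2$. The volume form is omitted when the metric is clear.

We identify $2$-forms with skew-symmetric matrices. Choose local frames $I_a$ of $\Lambda^+$ and $J_\alpha$ of $\Lambda^-$ ($a,\alpha=1,2,3$), each made of anticommuting orthogonal complex structures, with
\[
I_aI_b=-\delta_{ab}+\eps_{abc}I_c.
\]
Then $I_aJ_\alpha=J_\alpha I_a$. The sixteen matrices $\mathrm{Id},I_a,J_\alpha,I_aJ_\alpha$ are mutually orthogonal, and each has squared norm $4$. We regard $a,\alpha$ as indices in the bundles $\Lambda^\pm$, so that $\nabla$ acts on them and the symbols $I_a,J_\alpha$ are parallel. The curvature of $\Lambda^+$ and the Ricci tensor are
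\begin{equation}\label{curv}
[\nabla_i,\nabla_j]v_a=\eps_{abc}F^b_{ij}v_c,\qquad F^a=A_{ab}I_b+B_{a\alpha}J_\alpha,\qquad\ric=\frac S4\mathrm{Id}-B_{a\alpha}I_aJ_\alpha,
\end{equation}
where $A=W+\frac S{12}\mathrm{Id}$ and $B$ are blocks of the curvature operator. From now on $W=(W_{ab})$ denotes the symmetric trace-free matrix of $W^+$, that is, $W^+_{ijkl}=\frac12W_{ab}(I_a)_{ij}(I_b)_{kl}$ and $|W^+|^2=W_{ab}W_{ab}$. Since $|\mathring{\ric}|^2=4|B|^2$, we have
\begin{equation}\label{sigma f}
\sigma-|W|^2=\frac1{24}f(f+2m)-2|B|^2.
\end{equation}
The eigenvalues $w_a$ of $W$ satisfy
\begin{equation}\label{algebra}
w_a^2\leq\frac23|W|^2,\qquad\sum_aw_at_a^2\leq\frac1{\sqrt6}|W||t|^2\quad\text{whenever }t_1+t_2+t_3=0.
\end{equation}
The second inequality follows from Cauchy--Schwarz, because $\sum_a(t_a^2-\frac13|t|^2)^2=\frac16|t|^4$.

\subsection{The divergence of $W^+$}
We represent $\diver W^+$, and its contraction with $W^+$, by the vector fields
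\[
Z_a=I_b\nabla W_{ab},\qquad\xi=W_{ab}I_bZ_a,
\]
and we write $|Z|^2=\sum_a|Z_a|^2$. As $W$ is symmetric and trace-free,
\begin{equation}\label{constraint}
I_aZ_a=0,\qquad\text{or equivalently}\qquad\eps_{abc}Z_c=I_bZ_a-I_aZ_b.
\end{equation}
The second Bianchi identity $I_b\nabla A_{ab}=J_\alpha\nabla B_{a\alpha}$ becomes
\begin{equation}\label{bianchi}
J_\alpha\nabla B_{a\alpha}=Z_a+\frac1{12}I_a\nabla S.
\end{equation}
At a point where $W$ is diagonal, \eqref{curv} gives
\[
(I_c)_{ij}\nabla_i\nabla_jW_{ab}=2\pa{w_c+\frac S{12}}\eps_{abc}(w_a-w_b)\qquad\text{(no sum on $a,b,c$)}.
\]
It follows that $\diver Z_a=0$. It also follows that the matrix $L_{ab}:=\diver(I_bZ_a)$ is given by the classical Bochner--Weitzenb\"ock formula (see \cite{Derdzinski})
\begin{equation}\label{BW}
L=-\Delta W+\frac S2W-6W^2+2|W|^2\mathrm{Id}.
\end{equation}

We need the refined Kato inequality of \cite{GL} in a form which keeps track of $Z$. Set $\gamma=\nabla|W|$ and $\zeta=\xi/|W|$ where $W\neq0$, and $\gamma=\zeta=0$ elsewhere. Then $\gamma$ is the gradient of the Lipschitz function $|W|$ almost everywhere, and $|\zeta|\leq|Z|$.

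\begin{lemma}\label{lem kato}
On every oriented Riemannian four-manifold,
\begin{align}
|\nabla W|^2+|\gamma|^2+\ip\gamma\zeta&\geq\frac5{32}|Z|^2,\label{kato1}\\
\frac19|\nabla W|^2+\frac1{30}|Z|^2&\geq\frac2{15}|\gamma|^2.\label{kato2}
\end{align}
\end{lemma}

\begin{proof}
For a symmetric trace-free matrix of vectors $U_{ab}$, put $(TU)_a=I_bU_{ab}$. On triples satisfying \eqref{constraint}, the adjoint is $(T^*Z)_{ab}=-\frac12(I_bZ_a+I_aZ_b)$, and $TT^*=\frac52\mathrm{Id}$. Hence we have an orthogonal decomposition
\[
\nabla W=K+\frac25T^*Z,\qquad TK=0,
\]
with $|\nabla W|^2=|K|^2+\frac25|Z|^2$ and $W_{ab}K_{ab}=|W|(\gamma+\frac25\zeta)$. For a unit vector $e$ we have $|T(e\otimes W)|^2=|W|^2$. The projection of $e\otimes W$ onto $\ker T$ therefore has squared norm $\frac35|W|^2$, so $|W_{ab}K_{ab}|^2\leq\frac35|W|^2|K|^2$. Thus
\[
|\nabla W|^2\geq\frac25|Z|^2+\frac53\Big|\gamma+\frac25\zeta\Big|^2.
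\]
The left-hand side of \eqref{kato1} is then at least
\[
\frac25|Z|^2+\frac83|\gamma|^2+\frac73\ip\gamma\zeta+\frac4{15}|\zeta|^2\geq\frac25|Z|^2-\frac{39}{160}|\zeta|^2\geq\frac5{32}|Z|^2.
\]
The left-hand side of \eqref{kato2} is at least
\[
\frac5{27}\Big|\gamma+\frac25\zeta\Big|^2+\frac7{90}|\zeta|^2\geq\pa{\frac{27}5+\frac{72}{35}}^{-1}|\gamma|^2=\frac{35}{261}|\gamma|^2\geq\frac2{15}|\gamma|^2.\qedhere
\]
\end{proof}

\subsection{Bach-flat manifolds}
\begin{defi}
A four-manifold is \emph{Bach-flat} if its Bach tensor $\nabla_k\nabla_lW_{ikjl}+\frac12R_{kl}W_{ikjl}$ vanishes, where $W_{ikjl}$ is the full Weyl tensor.
\end{defi}

This condition is conformally invariant. The two halves of the Weyl tensor contribute equally to the Bach tensor (see \cite{Derdzinski,LeBrun}), so it is equivalent to
\[
\nabla_k\nabla_lW^+_{ikjl}+\frac12R_{kl}W^+_{ikjl}=0.
\]
We contract with $(I_aJ_\alpha)_{ij}$ and use $W^+_{ikjl}(I_aJ_\alpha)_{ij}=W_{ab}(I_bJ_\alpha)_{kl}$ together with \eqref{curv}. The Bach equation takes the form
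\begin{equation}\label{bach}
\diver(J_\alpha Z_a)=2(WB)_{a\alpha},
\end{equation}
where $WB$ is the matrix product.

\subsection{Conformal invariants}
The Gauss--Bonnet and signature formulas are
\begin{equation}\label{GB}
8\pi^2\chi(M)=\mathfrak W(g)+\int_M\sigma,\qquad12\pi^2\tau(M)=\int_M\pa{|W^+|^2-|W^-|^2}.
\end{equation}
In particular, $\int_M\sigma$ is conformally invariant, and \eqref{main ineq} is equivalent to $\int_M|W^+|^2\geq\int_M\sigma$.

The Yamabe invariant is
\[
Y(M,[g])=\inf_{\varphi\neq0}\frac{\int_M\pa{6|\nabla\varphi|^2+S\varphi^2}}{\|\varphi\|_{L^4}^2}.
\]
It is attained by a metric $\hat g\in[g]$ of constant scalar curvature, and $Y(M,[g])\leq8\sqrt6\,\pi$ (see \cite{LP}). Computing in $\hat g$, we get
\begin{equation}\label{yam sigma}
Y(M,[g])^2=24\int_M\sigma\,dV_g+12\int_M|\mathring{\ric}_{\hat g}|^2dV_{\hat g}.
\end{equation}
The $Q$-curvature $Q=\sigma-\frac16\Delta S$ obeys $e^{4u}Q_{e^{2u}g}=Q_g+P_gu$ (see \cite{CY}). Here $P_g$ is the Paneitz operator, which is self-adjoint and satisfies
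\[
\int_MuP_gu=\int_M\pa{(\Delta u)^2+\frac23S|\nabla u|^2-2\ric(\nabla u,\nabla u)}.
\]
Finally, in the equality case we use the following result.

\begin{theorem}[Theorem 1 of \cite{GL}]\label{thm GL}
A compact oriented Einstein four-manifold with $S>0$ and $W^+\not\equiv0$ satisfies $\int_M|W^+|^2\geq\frac1{24}\int_MS^2$. Equality holds exactly when $\nabla W^+\equiv0$.
\end{theorem}

\section{Existence results for the modified scalar curvature}\label{sec gauge}

We obtain the metric of Theorem \ref{thm gauge} by direct minimization. The natural functional is not coercive for small $\delta$. We therefore alter it where $f<0$, and then show that this region is empty for the minimizer.

\begin{proof}[Proof of Theorem \ref{thm gauge}]
In Steps 1--3, operators and integrals without a subscript refer to $g_0$. Let $h(t)=\delta t$ for $t\geq0$ and $h(t)=t$ for $t\leq0$. By assumption, the mean value $\eta$ of $Q_0-|W_0|^2$ is non-negative. Let $\psi$ be a smooth solution of $\Delta\psi=Q_0-|W_0|^2-\eta$. For $g=e^{2u}g_0$ put
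\[
v=e^{2u}f_g=f_0-6\Delta u-6|\nabla u|^2,
\]
so that $e^{2u}S_g=v+m_0$. On $W^{2,2}(M)\subset W^{1,4}(M)$ define $\mathcal F(u)=\int_M\Phi$, where
\[
\Phi=\frac12(\Delta u)^2+\frac{S_0}3|\nabla u|^2-\ric_0(\nabla u,\nabla u)+\psi\Delta u-\frac1{72}(v+m_0)^2+\frac1{12}v\,h(v).
\]

\emph{Step 1: existence of a minimizer.} Expressing $\Delta u$ in terms of $v$, we find
\[
\Phi=\frac12|\nabla u|^4+\frac16v|\nabla u|^2+\frac1{12}v\,h(v)+O\pa{1+|v|+|\nabla u|^2},
\]
with a remainder that is affine in $v$. Hence $\Phi$ is convex in $\Delta u$. Considering the cases $v\geq0$ and $v\leq0$ separately, we also see that
\begin{equation}\label{growth}
C^{-1}\pa{(\Delta u)^2+|\nabla u|^4}-C\leq\Phi\leq C\pa{(\Delta u)^2+|\nabla u|^4+1}.
\end{equation}
Thus $\mathcal F$ is weakly lower semicontinuous (\cite[Chapter 4]{Giusti}), and it is coercive on functions with zero mean. Since adding a constant to $u$ does not change $\mathcal F$, there is a minimizer $u\in W^{2,2}(M)$.

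The variation of $v$ in a direction $\varphi\in C^\infty(M)$ is $-6(\Delta\varphi+2\ip{\nabla u}{\nabla\varphi})=-6e^{2u}\Delta_g\varphi$. For smooth $u$, the first five terms of $\Phi$ therefore have variation
\[
\int_M(P_0u+\Delta\psi)\varphi+\frac16\int_MS_g\Delta_g\varphi\,dV_g=\int_Mk\varphi,\qquad k:=e^{4u}\sigma_g-|W_0|^2-\eta.
\]
The function $k$ is a polynomial of degree two in $\nabla^2u$ and $du\otimes du$, so this formula for the variation extends to $u\in W^{2,2}$ by density. The minimizer thus solves
\begin{equation}\label{EL}
\Delta h(v)-2\diver(h(v)\nabla u)=k
\end{equation}
in the sense of distributions.

\emph{Step 2: higher integrability.} On a small coordinate ball $D_{2r}$, let $\ell$ be the affine function for which $u-\ell$ and its first partial derivatives have zero mean. For $r\leq t<t'\leq2r$, compare $u$ with $u-\rho(u-\ell)$, where $\rho$ is a standard cut-off function between $D_t$ and $D_{t'}$. By \eqref{growth}, hole filling and the iteration lemma \cite[Lemma 6.1]{Giusti},
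\[
\int_{D_r}\pa{(\Delta u)^2+|\nabla u|^4}\leq C\int_{D_{2r}}\pa{\frac{|\nabla(u-\ell)|^2}{r^2}+\frac{|u-\ell|^2+|u-\ell|^4}{r^4}+|\nabla\ell|^4+1}.
\]
By the interior $L^2$ estimate for $u-\ell$, the right-hand side also controls $\int_{D_{r/2}}|\nabla^2u|^2$. Set $E=1+|\nabla^2u|^2+|\nabla u|^4$. The Sobolev--Poincar\'e inequalities for $W^{1,4/3}\subset L^2$ and $W^{1,2}\subset L^4$ now give
\[
r^{-4}\int_{D_{r/2}}E\leq C\pa{r^{-4}\int_{D_{2r}}E^{2/3}}^{3/2}.
\]
By Gehring's lemma (\cite[Chapter 6]{Giusti}), $u\in W^{2,p}$ for some $p>2$.

\emph{Step 3: regularity.} Suppose that $u\in W^{2,p}$ with $2<p<4$, and define $q,p'$ by $\frac1q=\frac2p-\frac14$ and $\frac1{p'}=\frac2p-\frac12$. Then $k\in L^{p/2}$ and $h(v)\nabla u\in L^q$, so \eqref{EL} gives $h(v)\in W^{1,q}\subset L^{p'}$. Since also $|\nabla u|^2\in L^{p'}$, we get $\Delta u\in L^{p'}$, that is, $u\in W^{2,p'}$.

This step doubles $\frac12-\frac1p$. Iterating, and letting $p$ approach $4$, we obtain $u\in W^{2,p}$ for all finite $p$. By \eqref{EL}, $h(v)$ is then H\"older continuous, and so is $v$. Schauder estimates give $u\in C^{2,\theta}$ for $\theta\in(0,1)$. In terms of $g$, equation \eqref{EL} reads
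\begin{equation}\label{ELg}
\Delta_gh(f)=\sigma_g-|W|_g^2-\eta e^{-4u}.
\end{equation}
The right-hand side is H\"older continuous, so $h(f)\in C^2$.

\emph{Step 4: positivity.} All quantities now refer to $g$. By H\"older's inequality,
\begin{equation}\label{positive}
\int_M\pa{6|\nabla\varphi|^2+f\varphi^2}\geq\pa{Y(M,[g_0])-2\sqrt6\,\|W^+\|_{L^2}}\|\varphi\|_{L^4}^2>0
\end{equation}
for every Lipschitz function $\varphi\not\equiv0$. Where $f<0$, equations \eqref{ELg} and \eqref{sigma f} give $\Delta f\leq\frac1{24}f^2\leq\frac16f^2$. Multiplying by $\varphi=\max\{-f,0\}$ and integrating, we get $\int_M(6|\nabla\varphi|^2+f\varphi^2)\leq0$. Hence $f\geq0$ and $h(f)=\delta f$. Now \eqref{ELg} yields
\[
\delta\Delta f\leq\sigma-|W|^2\leq\frac1{24}(f+2m)f.
\]
By the strong maximum principle, either $f>0$ or $f\equiv0$. The second alternative contradicts \eqref{positive} with $\varphi=1$.
\end{proof}

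\section{Vanishing results for the self-dual Weyl tensor}\label{sec vanishing}

In this section we prove Theorem \ref{thm vanishing}. We start with the integral formulas, in which we use the quantity
\[
\Pi:=|\nabla Z|^2-\frac14|L|^2-\frac32|WB|^2.
\]

\begin{lemma}\label{lem identities}
Let $g=e^{2u}g_0$, with $g_0$ Bach-flat and $u\in C^2(M)$, and let $\varphi\geq0$ be Lipschitz. Then $\Pi\geq0$ and
\begin{gather}
\int_M\varphi\ip LW=\int_M\pa{\varphi|Z|^2-\ip{\nabla\varphi}\xi},\label{id1}\\
\int_M\varphi\ip LW\geq\int_M\pa{\varphi|\nabla W|^2+\frac12\varphi f|W|^2+\frac12\ip{\nabla\varphi}{\nabla|W|^2}},\label{id2}\\
\int_M\pa{\varphi|Z|^2+B_{a\alpha}\ip{J_\alpha\nabla\varphi}{Z_a}}=2\int_M\varphi\ip{WB}B,\label{id3}\\
\int_M\pa{|\nabla Z|^2+\frac12|L|^2+\frac S2|Z|^2-6W_{ab}\ip{Z_a}{Z_b}}=6\int_M|WB|^2.\label{id4}
\end{gather}
\end{lemma}

\begin{proof}
Each statement involves at most two derivatives of $u$, and every smooth metric in $[g_0]$ is Bach-flat. By approximation in $C^2$, with $\varphi$ fixed, we may assume that $u$ is smooth.

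Expanding $\nabla Z_a$ in the basis $\mathrm{Id},I_b,J_\alpha,I_bJ_\alpha$, and using $\diver Z_a=0$ and \eqref{bach}, we have
\[
4|\nabla Z|^2=|L|^2+4|WB|^2+\sum_{a,b,\alpha}\pa{\diver(J_\alpha I_bZ_a)}^2.
\]
By \eqref{constraint} and \eqref{bach},
\[
\diver(J_\alpha I_bZ_a)-\diver(J_\alpha I_aZ_b)=2\eps_{abc}(WB)_{c\alpha}.
\]
The last sum is therefore at least $2|WB|^2$, which proves $\Pi\geq0$.

Identity \eqref{id1} follows from $L_{ab}=\diver(I_bZ_a)$ by integration by parts. Inequality \eqref{id2} follows in the same way from \eqref{BW}, because $6\operatorname{tr}W^3\leq\frac12m|W|^2$ by \eqref{algebra}. To get \eqref{id3}, multiply \eqref{bach} by $\varphi B_{a\alpha}$, integrate by parts and use \eqref{bianchi}. The term containing $\nabla S$ vanishes by \eqref{constraint}.

It remains to prove \eqref{id4}. Define
\[
p=\eps_{abc}A_{bd}\ip{Z_a}{I_dZ_c},\qquad q=\eps_{abc}B_{b\alpha}\ip{Z_a}{J_\alpha Z_c}.
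\]
Using both forms of \eqref{constraint} and the relation $I_dI_a=-2\delta_{ad}-I_aI_d$, we find
\begin{align*}
p&=2A_{ab}\ip{Z_a}{Z_b}-(\operatorname{tr}A)|Z|^2=2W_{ab}\ip{Z_a}{Z_b}-\frac S{12}|Z|^2,\\
q&=B_{b\alpha}\ip{Z_a}{I_bJ_\alpha Z_a}=\frac S4|Z|^2-\ric(Z_a,Z_a).
\end{align*}
Since $(I_b)_{ij}(I_b)_{kl}-(J_\alpha)_{ij}(J_\alpha)_{kl}=2\eps_{ijkl}$, integration by parts, \eqref{curv} and the first Bianchi identity give
\begin{equation}\label{first}
\int_M\pa{|L|^2-4|WB|^2}=2\int_M\eps_{ijkl}\nabla_iZ_{aj}\nabla_kZ_{al}=2\int_M\eps_{abc}\ip{Z_a}{(*F^b)Z_c}=2\int_M(p-q).
\end{equation}
On the other hand, the skew-symmetric part of $\nabla Z$ has squared norm $\frac14|L|^2+|WB|^2$. Commuting derivatives and using $\diver Z_a=0$, we obtain
\begin{align}\label{second}
\int_M\pa{|\nabla Z|^2-\frac12|L|^2-2|WB|^2}&=\int_M\nabla_iZ_{aj}\nabla_jZ_{ai}\\
&=\int_M\pa{p+q-\ric(Z_a,Z_a)}=\int_M\pa{p+2q-\frac S4|Z|^2}.\notag
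\end{align}
In the sum of \eqref{first} and \eqref{second} the term $q$ cancels, and the result is \eqref{id4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm vanishing}]
By \eqref{sigma f}, the hypothesis is
\begin{equation}\label{super}
f>0,\qquad|B|^2-\frac1{48}f(f+2m)\leq-\frac1{18}\Delta f.
\end{equation}
We derive five integral inequalities and then add them with positive coefficients.

First, diagonalize $W$ and apply \eqref{algebra} to each component of the vectors $I_1Z_1,I_2Z_2,I_3Z_3$, whose sum is zero. This gives $6W_{ab}\ip{Z_a}{Z_b}\leq\frac12m|Z|^2$. Moreover, $|WB|^2\leq\frac23|W|^2|B|^2$. Hence \eqref{id4} implies
\begin{equation}\label{A}
\int_M\pa{\Pi+\frac34|L|^2+\frac12f|Z|^2-3|W|^2|B|^2}\leq0.
\end{equation}

Second, compare \eqref{id1} and \eqref{id2} with $\varphi=m$. We obtain
\[
\int_Mm\pa{|\nabla W|^2+|\gamma|^2+\ip\gamma\zeta+\frac12f|W|^2}\leq\int_Mm|Z|^2,
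\]
and \eqref{kato1} yields
\begin{equation}\label{B}
\int_M\pa{mf|W|^2-\frac{27}{16}m|Z|^2}\leq0.
\end{equation}

Third, take $\varphi=m$ in \eqref{id3}. By \eqref{algebra}, $2m\ip{WB}B\leq8|W|^2|B|^2$. The three vectors $J_\alpha\nabla m$ are orthogonal and have length $2\sqrt6\,|\gamma|$. Therefore
\begin{equation}\label{C}
\int_M\pa{m|Z|^2-8|W|^2|B|^2-2\sqrt6\,|\gamma||B||Z|}\leq0.
\end{equation}

Fourth, multiply \eqref{super} by $|W|^2$, integrate by parts and use \eqref{id2} with $\varphi=f$. Since $\frac1{18}-\frac1{48}=\frac5{144}$, we get
\begin{equation}\label{D}
\int_M\pa{|W|^2|B|^2+\frac19f|\nabla W|^2-\frac19f\ip LW+\frac5{144}f^2|W|^2-\frac1{24}mf|W|^2}\leq0.
\end{equation}

The fifth inequality is of Hardy type. Multiply \eqref{super} by $|Z|^2/f$ and integrate by parts. With $\Theta=\nabla\log f\otimes Z$, this gives
\begin{equation}\label{hardy}
\int_M\pa{\frac{|B|^2|Z|^2}f-\frac1{48}(f+2m)|Z|^2}\leq\frac1{18}\int_M\pa{2\ip{\nabla Z}\Theta-|\Theta|^2}.
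\end{equation}
Let $V_a=\frac14fW_{ab}I_b$, so that
\[
|V|^2=\frac14f^2|W|^2,\qquad\ip V{\nabla Z}=\frac14f\ip LW,\qquad\ip V\Theta=\frac14\ip{\nabla f}\xi.
\]
Completing the square,
\begin{align*}
2\ip{\nabla Z}\Theta-|\Theta|^2&\leq|\nabla Z-V|^2+2\ip V\Theta\\
&=|\nabla Z|^2-\frac12f\ip LW+\frac14f^2|W|^2+\frac12\ip{\nabla f}\xi.
\end{align*}
By \eqref{id1}, $\int_M\ip{\nabla f}\xi=\int_Mf(|Z|^2-\ip LW)$. Also, $|\nabla Z|^2\leq\Pi+\frac14|L|^2+|W|^2|B|^2$. Inserting these facts into \eqref{hardy}, we arrive at
\begin{multline}\label{E}
\int_M\bigg[\frac{|B|^2|Z|^2}f-\frac1{24}m|Z|^2-\frac7{144}f|Z|^2\\
-\frac1{18}\pa{\Pi+\frac14|L|^2-f\ip LW+\frac14f^2|W|^2+|W|^2|B|^2}\bigg]\leq0.
\end{multline}

We now form the combination
\[
\frac5{48}\,\eqref{A}+\frac1{24}\,\eqref{B}+\frac1{12}\,\eqref{C}+\eqref{D}+\frac5{16}\,\eqref{E}.
\]
The terms $mf|W|^2$ cancel. So do the terms $m|Z|^2$, because $\frac1{12}=\frac9{128}+\frac5{384}$. What is left is
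\begin{align}\label{final}
0\geq{}&\int_M\pa{\frac{25}{288}\Pi+\frac1{288}|W|^2|B|^2}\\
&+\int_M\left[f\pa{\frac19|\nabla W|^2+\frac{85}{2304}|Z|^2}+\frac5{16}\frac{|B|^2|Z|^2}f-\frac1{\sqrt6}|\gamma||B||Z|\right]\notag\\
&+\frac1{1152}\int_M\pa{85|L|^2-108f\ip LW+35f^2|W|^2}.\notag
\end{align}
The first integrand is non-negative. Since $\frac{85}{2304}>\frac1{30}$, inequality \eqref{kato2} shows that the second integrand is at least
\[
\frac2{15}f|\gamma|^2+\frac5{16}\frac{|B|^2|Z|^2}f-\frac1{\sqrt6}|\gamma||B||Z|=\pa{\sqrt{\frac{2f}{15}}\,|\gamma|-\sqrt{\frac5{16f}}\,|B||Z|}^2\geq0.
\]
The third integrand is a positive definite quadratic form in $(L,fW)$, because
\[
108^2=11664<11900=4\cdot85\cdot35.
\]
Hence \eqref{final} forces $fW\equiv0$. As $f>0$, we conclude that $W\equiv0$.
\end{proof}

\begin{rem}
The value $\delta=\frac19$ is a compromise. Increasing $\delta$ strengthens the term $f|\nabla W|^2$ in \eqref{D}, which absorbs the cubic term of \eqref{C}. It also enlarges the mixed term $f\ip LW$, which has to be controlled by \eqref{A}. This choice does not affect the constant in Theorem \ref{thm main}, since the hypotheses of Theorem \ref{thm gauge} do not depend on $\delta$.
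\end{rem}

\section{Isolation results for the Weyl functional on Bach-flat manifolds}\label{sec isolation}

We now combine the two previous sections.

\begin{proof}[Proof of Theorem \ref{thm main}]
Assume that $W^+\not\equiv0$ and $\int_M|W^+|^2\leq\int_M\sigma$. We have to show that equality holds and that $[g]$ is as in the statement. By \eqref{yam sigma},
\begin{equation}\label{chain}
Y(M,[g])^2\geq24\int_M\sigma\geq24\int_M|W^+|^2>0.
\end{equation}
As $Y(M,[g])\geq0$, this gives $Y(M,[g])\geq2\sqrt6\,\|W^+\|_{L^2}$. If this inequality were strict, Theorem \ref{thm gauge} with $\delta=\frac19$ and Theorem \ref{thm vanishing} would give $W^+\equiv0$. So the first two inequalities in \eqref{chain} are equalities.

By \eqref{yam sigma}, any Yamabe minimizer $\hat g\in[g]$ is then Einstein, with $S>0$ and $\int_M|W^+|^2=\frac1{24}\int_MS^2$. By Theorem \ref{thm GL}, $W^+$ is parallel for $\hat g$. Formula \eqref{BW} now gives $\frac S2W=6W^2-2|W|^2\mathrm{Id}$, so the eigenvalues of $W^+$ are $\frac S6,-\frac S{12},-\frac S{12}$. The eigenline of $\frac S6$ is parallel. On $M$, or on a double cover, it is spanned by a parallel self-dual form, which is a K\"ahler form after normalization.

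Conversely, a K\"ahler--Einstein metric satisfies $|W^+|^2=\frac1{24}S^2=\sigma$ at every point, so equality holds in \eqref{main ineq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm class}]
By \eqref{GB} and \eqref{pinch}, $\int_M\sigma>0$. Thus $Y(M,[g])>0$ by \eqref{yam sigma}.

Suppose first that neither $W^+$ nor $W^-$ vanishes identically. Adding the inequalities of Theorem \ref{thm main} for the two orientations, we get $\mathfrak W(g)\geq\frac{16\pi^2}3\chi(M)$. Both are therefore equalities. By the previous proof, a Yamabe minimizer is Einstein with $S>0$, and its tensors $W^\pm$ are parallel and non-zero. It is thus locally symmetric. By the classification of four-dimensional symmetric spaces, its universal cover is homothetic to the product of two unit spheres. Every quotient of this product gives equality in \eqref{pinch}.

Otherwise, we may orient $M$ so that $W^-\equiv0$. Then $b^-(M)=0$, by the Weitzenb\"ock formula for anti-self-dual forms in a conformal metric with $S>0$. By \cite[Corollary B]{CGY02}, a conformal class with $Y>0$ and $\int_M\sigma>0$ contains a metric of positive Ricci curvature, so $\pi_1(M)$ is finite. Hence $\chi(M)=2+\tau(M)$ with $\tau(M)\geq0$, and $\mathfrak W(g)=12\pi^2\tau(M)$. Inequality \eqref{pinch} now gives $\tau(M)\in\{0,1\}$, and it is strict in both cases. Moreover,
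\[
\int_M\sigma=\pa{16-4\tau(M)}\pi^2\geq12\pi^2.
\]
The universal cover has positive Yamabe invariant, which is at most $8\sqrt6\,\pi$. By \eqref{yam sigma} it satisfies $\int\sigma\leq16\pi^2$, so $M$ is simply connected.

If $\tau(M)=0$, then $g$ is locally conformally flat, and $(M,g)$ is conformal to $\mathbb S^4$ by Kuiper's theorem (\cite{Kuiper}). If $\tau(M)=1$, we apply Poon's theorem (\cite{Poon}): a compact simply connected self-dual manifold with positive scalar curvature and signature one is conformal to $\mathbb{CP}^2$ with the Fubini--Study metric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor gap}]
Part (i) is Theorem \ref{thm class} for a simply connected manifold with $\chi(M)=2$.

For (ii), orient $M$ so that $\tau(M)=1$. By \eqref{GB},
\[
\int_M|W^-|^2=\frac12\pa{\mathfrak W(g)-12\pi^2}\leq4\pi^2=\frac{4\pi^2}3\pa{2\chi(M)-3\tau(M)}.
\]
Suppose that $W^-\not\equiv0$. Then equality holds in Theorem \ref{thm main} for the opposite orientation. Being simply connected, $M$ carries an anti-self-dual K\"ahler form, which contradicts $b^-(M)=0$. Thus $W^-\equiv0$ and $\mathfrak W(g)=12\pi^2$, and Theorem \ref{thm class} applies.
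\end{proof}

\end{document}
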